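\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{coro}[proposition]{Corollary}
\newcommand{\pf}{\noindent{\sl Proof:}\ }
\newcommand{\fin}{\ $\diamond$\medskip}
\newcommand{\thm}[2]{\medskip\noindent{\bf Theorem #1.}\ {\sl #2}\medskip}
\newcommand{\cA}{{\cal A}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cX}{{\cal X}}
\newcommand{\bN}{{\bf N}}
\newcommand{\hI}{\hat{\rm I}}
\newcommand{\I}{{\rm I}}
\newcommand{\II}{{\rm II}}
\newcommand{\III}{{\rm III}}
\newcommand{\e}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\di}{\partial_\infty M}
\newcommand{\Hor}{{\rm Hor}}
\newcommand{\Hess}{{\rm Hess}\,}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\artanh}{{\rm artanh}\,}
\newcommand{\HH}{{\mathbb H}^3}
\newcommand{\CP}{{\mathbb{CP}}^1}

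\title{A prime geodesic theorem\\ for convex surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

The closed geodesics of a closed negatively curved manifold are dense in its unit tangent bundle. The theorems of Margulis and Bowen say much more:
\begin{itemize}
\item[(i)] the number of oriented closed geodesics of length at most $A$ is asymptotic to $e^{hA}/hA$, where $h$ is the topological entropy of the geodesic flow,
\item[(ii)] these geodesics equidistribute towards the measure of maximal entropy.
\end{itemize}
This article proves statements of the same kind for convex surfaces.

Let $N$ be a closed connected oriented $3$-manifold of curvature at most $-1$, and let $0<k<1$. A {\it $k$-surface} is a locally convex immersed surface whose principal curvatures satisfy $\kappa_1\kappa_2=k$. The pointed $k$-surfaces, together with the unit normal bundles of geodesics, or {\it tubes}, form a compact laminated space $\cN$. Labourie proved that its compact leaves of arbitrarily large genus are dense \cite[Theorem F]{L2}. He asked how many compact leaves there are, and whether they equidistribute (\cite[\S1.2, questions (ii) and (iii)]{L2}, \cite[\S3.5.2]{L3}).

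As in \cite{L2}, the {\it area} of a compact leaf $S$ is
$$\cA(S)=\frac1{2\pi}\int_S(\kappa_1+\kappa_2)\,dA .$$
With this normalisation, the area of a tube is the length of its geodesic. Let $m_S$ be the probability measure on $\cN$ carried by $S$ and proportional to this density. Let $\bN(A)$ be the number of compact leaves of area at most $A$, and $\bN(A,g)$ the number of those of genus $g$. All leaves are counted, $\pi_1$-injective or not, and a multiple cover is not a new leaf.

We say that a {\it typical} leaf of a family has a property if the proportion having it, among the members of area at most $A$, tends to $1$. A typical leaf is {\it close to} a set of measures if this holds for the property $m_S\in{\cal U}$, for every weak neighbourhood ${\cal U}$ of that set.

\subsection{Leaves of fixed genus}

\thm{A}{For every $g\geq2$, as $A\to\infty$,
$$\bN(A,g)\sim\frac{w_g\,Z^{2g-2}}{h\,(3g-4)!\,\|m\|^{3g-3}}\;A^{3g-4}\,e^{hA}.$$}

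Here $w_g=\sum1/|\Aut\,G|$, summed over the connected trivalent graphs with $2g-2$ vertices, loops and multiple edges allowed. The number $\|m\|$ is the mass of the Bowen--Margulis measure. The constant $Z>0$ is an integral over the $k$-surfaces with three cusps, defined in \ref{pants}. In particular the entropies $ent_g$ of \cite{L2} are all equal to $h$.

Choosing a geodesic according to the measure of maximal entropy, then a unit normal vector uniformly, defines a probability measure $m_{\cal T}$ on the pointed tubes.

\thm{B}{For every $g\geq2$, a typical leaf of genus $g$ is close to $m_{\cal T}$.}

The reason is that a typical leaf of genus $g$ bounds a thin neighbourhood of a trivalent graph with long edges. Free subgroups and geodesic graphs have been counted by L.~Bowen \cite{LB} and by Erlandsson and Souto \cite{ES}. The latter obtain the same power of $A$ for trivalent graphs in a hyperbolic surface, and the count in \ref{count} is of the same nature. Our main task is to show that all the other leaves are negligible.

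\subsection{Leaves of arbitrary genus}

Let $a>0$ be the infimum of $\cA(S)/|\chi(S)|$ over all closed $k$-surfaces.

\thm{C}{We have $\log\bN(A)\sim a^{-1}A\log A$. A typical leaf has area $(1+o(1))A$ and genus $(1+o(1))A/2a$.}

When $N$ is hyperbolic, each oriented totally geodesic plane has an equidistant $k$-surface. These form a subset $\cP$ of $\cN$, which is a copy of the unit tangent bundle and carries the Liouville probability $m_\cP$. Its compact leaves come from the closed totally geodesic immersed surfaces.

\thm{D}{Suppose $N$ is hyperbolic. Then $a=2\sqrt k/(1-k)$. Put $X=A/a$.
\begin{itemize}
\item[(i)] If $\cP$ has no compact leaf, a typical leaf is close to $m_\cP$, and $(\log\bN(A)-X\log X)/A\to-\infty$.
\item[(ii)] Otherwise, let $\chi_0$ be the least value of $|\chi(P)|$ over the compact leaves $P$ of $\cP$. Then
$$\log\bN(A)=X\log X-(1+\log\chi_0)X+o(A),$$
and a typical leaf is close to the finite set $\{m_P : P\subset\cP,\ |\chi(P)|=\chi_0\}$.
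\end{itemize}}

Thus the compact leaves are dense, but in fixed genus, and in constant curvature, they accumulate statistically on finite dimensional subsets of $\cN$.

The closest earlier results are due to Alvarez, Lowe and Smith. Following \cite{CMN}, they count quasi-Fuchsian $k$-surfaces by their induced area \cite{ALS1}, and nearly Fuchsian ones by $\cA$ \cite{ALS2}. The second paper records Labourie's question as open beyond this class. The coding by triangulations in \ref{tri}, and the use of covers for lower bounds, come from Kahn and Markovi\'c \cite{KM2}. Kahn, Markovi\'c and Smilga \cite{KMS} showed that nearly Fuchsian surface subgroups, ordered by genus, concentrate on the totally geodesic surfaces when there are any. The argument of \ref{liouville} is an adaptation of theirs. They conjecture that only the surfaces of least genus are charged, and Theorem D(ii) is the counterpart of that conjecture for $k$-surfaces.

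Two points are left open.

(i) In variable curvature and arbitrary genus, we do not identify the limit measures.

(ii) When several leaves realise $\chi_0$, we do not know how the mass is shared among them.

\subsection{Structure of the article}

\noindent{\bf 2} - {\sl Definitions.} We state the known results that we use, and code a leaf by a triangulation.

\noindent{\bf 3} - {\sl Convergence of solutions.} We give a criterion for the convergence of $k$-surfaces.

\noindent{\bf 4} - {\sl Necks.} We describe the thin part of a leaf and compute its area.

\noindent{\bf 5} - {\sl An upper bound in fixed genus.} This is the central estimate.

\noindent{\bf 6} - {\sl Trivalent leaves.} We prove Theorems A and B.

\noindent{\bf 7} - {\sl Covers with a handle.} We prove Theorem C.

\noindent{\bf 8} - {\sl Constant curvature.} We prove Theorem D.

\section{Definitions}

Let $M$ be the universal cover of $N$, $\Gamma$ the deck group, $o\in M$ a base point, and $\Hor:UM\to\di$ the map sending a unit vector to the forward endpoint of its geodesic. The letters $c$ and $C$ denote positive constants which may change from line to line.

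\subsection{Leaves}

A $k$-surface is connected, has a unit normal $\nu$ whose shape operator $B=\nabla\nu$ is positive with determinant $k$, and is complete for the metric $\hI=\I+\III/k$. On a tube we put $\hI=dt^2+d\theta^2/k$. A {\it leaf} is a $k$-surface or a cover of a tube, regarded as an immersion $\nu$ into $UN$ or $UM$. In both cases $\hI$ is induced by a fixed metric on $UN$. Distances on a leaf refer to $\hI$ unless $\I$ is mentioned.

Every leaf covers a unique {\it primitive} leaf, its minimal representative in \cite[\S8]{L2}. The space $\cN$ consists of the pointed primitive leaves, with the topology of infinite jets at the base point.

Put $H=\kappa_1+\kappa_2$. The area form of $\hI$ is $H\,dA/\sqrt k$, so $\cA$ is a constant multiple of the $\hI$-area. The function
$$\varphi=\sqrt k/H\leq1/2$$
is the ratio of the two area forms. It extends continuously to $\cN$ and vanishes exactly on the tubes. By the Gauss equation, the curvature of $\I$ is bounded, and at most $k-1$. A closed $k$-surface therefore has genus at least $2$ and $\I$-area comparable to $|\chi|$. In particular $a>0$.

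\subsection{Plateau problems}

A {\it Plateau problem} is a connected surface $Y$ with a local homeomorphism $D:Y\to\di$. A {\it morphism} is a continuous map commuting with $D$. A leaf in $M$ {\it solves} the problem $D=\Hor\circ\nu$. A {\it closed} problem is one on the universal cover of a closed surface, equivariant under a representation in $\Gamma$. We use three known results.

\begin{itemize}
\item[(a)] {\it Compactness} (\cite{L1}, \cite[\S\S4, 8]{L2}, \cite[\S4.1]{Sm}). Every sequence of pointed leaves in $N$ has a subsequence converging smoothly, in the pointed sense, to a pointed leaf. In particular leaves have uniformly bounded geometry.
\item[(b)] {\it Existence and uniqueness} (\cite[Theorems A--E]{L2}, \cite[Theorem 1.2.2]{Sm}). A covering of $\di$ minus at most two points is solved by no $k$-surface. Every other problem is solved by a unique $k$-surface. A closed problem of genus at least $2$ is solved by a closed $k$-surface in $N$. Coverings of $\di$ minus two points are solved by tubes.
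\item[(c)] {\it Stability} (\cite[Theorem 1.1.1]{Sm}). Identify $\di$ with $\partial_\infty\HH$ by a homeomorphism. The map sending a pointed leaf of $\HH$ to the pointed leaf of $M$ with the same Plateau problem is a homeomorphism.
\end{itemize}

By Perelman's theorem $N$ also carries a hyperbolic metric, and we identify $\di$ with $\CP$ equivariantly. The homeomorphism in (c) then descends to the compact spaces of leaves, where it is uniformly continuous. A region of a leaf which has bounded diameter for one ambient metric thus has bounded diameter for the other.

\subsection{Straightening}\label{straight}

\begin{lemma}\label{local}
There are arbitrarily small $r_0,\e_0>0$ such that, for every leaf $S$ in $M$ and every $x\in S$, the map $D$ is injective on $B(x,r_0)$, and $D(B(x,r_0/4))$ contains $\Hor(u)$ whenever $d(u,\nu(x))\leq\e_0$.
\end{lemma}

\pf The fibres of $\Hor$ are the graphs of the vector fields $-\nabla\beta$, where $\beta$ is a Busemann function. Their tangent spaces vary continuously. They are transverse to every leaf, since $B\geq0$ while $-\Hess\beta<0$ on horospheres. By (a) the transversality is uniform. A small disc in a leaf thus meets each fibre at most once, and meets every fibre passing close enough to its centre.\fin

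Fix such $r_0,\e_0$, small compared with the injectivity radius of $UN$. Let $S,S'$ be closed $k$-surfaces, and $\psi$ a continuous map from a part of $S$, or of its universal cover, to $S'$, with $d(\nu,\nu'\circ\psi)\leq\e_0$. The {\it straightening} of $\psi$ sends $x$ to the point of $B(\psi(x),r_0/4)$ which has the same horizon as $x$, for nearby lifts to $M$. Lemma \ref{local} has the following consequences.

\begin{itemize}
\item[-] If $d(\psi_1(x),\psi_2(x))\leq r_0/2$, the straightenings of $\psi_1$ and $\psi_2$ agree at $x$, hence on every connected set containing $x$ on which both are defined.
\item[-] If straightenings glue to a map $S\to S'$, this map is a covering and a morphism. By (b), $S=S'$ when both are primitive.
\end{itemize}

\subsection{Triangulations}\label{tri}

Fix $\delta_0$ much smaller than $\e_0$. A {\it net} in a closed leaf is a $\delta_0/2$-separated and $\delta_0$-dense subset. We triangulate closed leaves by Delaunay triangulations of nets. These are geodesic, their angles are bounded below, and the number of triangles is comparable to $\cA(S)$.

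Partition $UN$ into finitely many sets of diameter at most $\e_0/10$, and give each vertex $v$ the set containing $\nu(v)$ as its {\it coarse label}. By \ref{straight}, a primitive leaf is determined by its labelled triangulation.

Consider any map, that is, any cellularly embedded graph, with $e$ edges on a surface of genus $g$. Removing the edges crossed by a spanning tree of the dual graph leaves a {\it cut graph}, which has a single face. The cut graph consists of a spanning tree and $2g$ {\it free} edges.

\begin{lemma}\label{maps}
There are at most $C^e e^{2g}$ such maps. At most $C_L^e\,e^{2g-s/C_L}$ of them are trivalent and have cycles of length at most $L$ spanning a subspace of dimension at least $s$ of $H_1(\,\cdot\,;{\mathbb Z}/2)$.
\end{lemma}

\pf The map is determined by three data: the plane tree with the $4g$ halves of the free edges attached to it, the pairing of these half-edges, and the non-crossing chords in the single face. The first and the last take at most $C^e$ values. The pairing takes at most $(4g)^{2g}$ values.

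In the second case, each short cycle meets boundedly many others, so we can select $s/C_L$ disjoint independent ones. Their complement is connected. We may therefore choose a cut graph containing them, and a tree containing all but one edge of each. Each of these remaining edges joins two vertices at distance at most $L$ in the tree, so it is paired in at most $C_L$ ways.\fin

Since $g\leq CA$, we obtain for $A\geq 2$
\begin{equation}\label{crude}
\bN(A,g)\leq C^AA^{2g},\qquad \log\bN(A)\leq a^{-1}A\log A+CA.
\end{equation}
Tubes contribute only exponentially many leaves, and we ignore them from now on.

\section{Convergence of solutions}

The aim of this section is Proposition \ref{crit}. We work in $\HH$, and then pass to $M$ by (c).

\subsection{The metric at infinity}

On a leaf in $\HH$, the metric $\tau=\I+2\II+\III$ is uniformly bi-Lipschitz to $\hI$. At a point $y$, it is the pull-back by $D$ of the visual metric seen from the foot of $\nu(y)$. Write $\tau=e^{2u}|dz|^2$ in a projective chart. By Epstein's formulas \cite{Ep}, $\nu(y)$ is a continuous function of the $1$-jet of $u$ at $y$, and the eigenvalues of
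\begin{equation}\label{eps}
\Hess u-du\otimes du+\tfrac12|du|^2|dz|^2
\end{equation}
with respect to $\tau/2$ are $s_j=(1-\kappa_j)/(1+\kappa_j)$. For a $k$-surface, $|s_j|<1$ and $\artanh s_1+\artanh s_2=-\frac12\log k>0$.

The solution for a round disc is an equidistant surface. Its metric $\tau$ is $c_k=(1+\sqrt k)/(1-\sqrt k)$ times the Poincar\'e metric. For a closed $k$-surface in a hyperbolic manifold, the Gauss--Bonnet formula gives
\begin{equation}\label{areatau}
{\rm Area}(\tau)=2\pi\cA(S)+2\pi\frac{1+k}{1-k}|\chi(S)|.
\end{equation}

\begin{lemma}\label{max}
If an open set has morphisms into two $k$-surfaces, the ratio $\tau'/\tau$ of their metrics has no local maximum greater than $1$. If a round disc has a morphism into a $k$-surface, then $\tau$ is at most $c_k$ times its Poincar\'e metric.
\end{lemma}

\pf At a local maximum with value $1/\lambda>1$, formula (\ref{eps}) gives $s'_j\leq\lambda s_j$ for the ordered eigenvalues. Since $s_1+s_2>0$, the function $\lambda\mapsto\sum\artanh(\lambda s_j)$ is strictly increasing on $[0,1]$. This contradicts the equation. For the second assertion, compare with slightly smaller discs, whose metrics blow up at their boundary.\fin

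\subsection{A criterion}

\begin{proposition}\label{crit}
Let $Y$ be a leaf, $U_i$ an exhaustion of $Y$ by open sets, and $\sigma_i:U_i\to S_i$ morphisms into $k$-surfaces. Suppose there is a complete metric $\tau_0$ on $Y$ such that, on each compact set, $\sigma_i^*\tau_i\geq\tau_0$ for large $i$. Then $\nu_i\circ\sigma_i\to\nu$ locally uniformly, both in $\HH$ and in $M$.
\end{proposition}

\pf The functions $u_i$ are locally bounded below by hypothesis, and above by Lemma \ref{max}. Along a gradient line parametrised by arc length, (\ref{eps}) gives $|du_i|'\geq\frac12|du_i|^2-C$. A large gradient would blow up within a short distance, so $du_i$ is locally bounded. Hence $\nu_i\circ\sigma_i$ is locally bounded, and $\sigma_i$ is locally uniformly Lipschitz.

By (a), along a subsequence, $S_i$ converges to a leaf $S_\infty$ and $\sigma_i$ to a morphism $\sigma:Y\to S_\infty$. The metric $\sigma^*\tau_\infty\geq\tau_0$ is complete, so $\sigma$ is a covering. By (b), $\nu_\infty\circ\sigma=\nu$. The statement in $M$ follows from (c).\fin

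By (a), the images then converge smoothly, and the areas of corresponding compact domains with piecewise smooth boundary converge.

\begin{coro}\label{haus}
Let $\Lambda_i\subset\di$ be closed sets with at least three points and connected complement, converging in the Hausdorff topology to a set $\Lambda$ of two or three points. Then the solutions for $\di\setminus\Lambda_i$ converge to the solution for $\di\setminus\Lambda$, in the sense of Proposition \ref{crit}.
\end{coro}

\pf By Lemma \ref{local}, each $z\notin\Lambda_i$ lies in a round disc missing $\Lambda_i$ whose Poincar\'e metric at $z$ is at most $C\tau_i$. The diameter of $\Lambda_i$ is bounded below, so $\tau_i\geq c|dz|^2/d(z,\Lambda_i)^2$ for the spherical metric. The metric $|dz|^2/d(z,\Lambda)^2$ is complete on the complement of $\Lambda$.\fin

\section{Necks}

Consider a geodesic segment of length $L$ in $M$, prolong it by $2$ at each end, and take the $m$-fold cover of its unit normal bundle. Suppose this annulus has an embedding $\sigma$ into a $k$-surface such that $\nu\circ\sigma$ is $\e$-close to the canonical map in the $C^2$ norm. We call the image of the part over the original segment an {\it $\e$-neck} of degree $m$ and length $L$.

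\subsection{The area of a neck}

\begin{lemma}\label{neck}
For $\e$ small in terms of $m$, the area of an $\e$-neck is $mL+O(\e)$, where the constant depends on $m$ but not on $L$.
\end{lemma}

\pf Let $b$ be the distance to the point of the geodesic lying $3$ units before the segment, and $V=\nabla b$. Then $\Hess b$ is bounded on the neck, and is at least the ambient metric on $V^\perp$. Write $\nu=sV+qu$, with $u\perp V$ a unit vector and $q=|\nabla^Sb|=1+O(\e)$. The level curves of $b$ are circles of $\I$-length $O(\e)$. Up to an error $O(\e)$, we may assume that the neck is bounded by two of them, at levels differing by $L$. Let $e=\nabla^Sb/q$, and let $t=V\times u$ be the unit tangent to the level curves.

On the tube, the field corresponding to $e$ is parallel. The connection form $\langle\nabla e,t\rangle$ is thus $O(\e)$ for the metric $\hI$. By the Gauss--Bonnet formula and $K_\I\leq k-1$, the $\I$-area of the neck is $O(\e)$.

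Put $\alpha=\langle\nabla u,V\times u\rangle$. Differentiating $\nu$ gives $\II(t,t)=q\,\alpha(t)+O(1)$. Along a level curve, $u$ turns $m$ times in a local frame of $V^\perp$ with bounded connection form. Therefore $\oint\alpha=2\pi m+O(\I\mbox{-length})$. The coarea formula gives
$$\int\II(t,t)\,dA=2\pi mL+O(\I\mbox{-area})=2\pi mL+O(\e).$$

It remains to bound $\int\II(e,e)\,dA$. Let $Q=H\,{\rm Id}-B$, a positive operator. Its divergence is bounded by the Codazzi equation, and ${\rm tr}(QB)=2k$. Hence
$${\rm div}(Q\nabla^Sb)={\rm tr}(Q\,\Hess b)+O(1)\geq H-q^2\II(t,t)-C\geq\II(e,e)-C.$$
The flux of $Q\nabla^Sb$ through a level curve is $\oint q\,\II(t,t)=2\pi m+O(\e)$. The fluxes at the two ends cancel up to $O(\e)$, so $0\leq\int\II(e,e)\,dA\leq O(\e)$.\fin

\subsection{Flat charts}

\begin{lemma}\label{flat}
Given $R'$ and $\e$, there is $\varphi_0>0$ with the following property. If $S$ is a closed $k$-surface and $\varphi(p)\leq\varphi_0$, then there is a $\pi_1$-injective embedding into $S$, centred at $p$, of a ball of radius $R'$ in a non-compact cover $T$ of a tube, under which the maps to $UN$ are $\e$-close in the $C^2$ norm.
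\end{lemma}

\pf By (a), any sequence with $\varphi(p_i)\to0$ subconverges to a cover $T$ of a tube. This is a flat plane or cylinder, since the surfaces $S_i$ are not tori. Suppose the core of the cylinder is null-homotopic in $N$. It is then a multiple of a normal circle, and the $\I$-length of the corresponding curve in $S_i$ tends to $0$. On both sides of this curve there are points at $\I$-distance at least $1/2$ from it. As $\I$ has negative curvature, the curve bounds no disc.\fin

Fix a further parameter $w\geq1$, with $R'$ much larger than $w$. A point $p$ as above is
\begin{itemize}
\item[-] {\it wide} if $T$ is a plane, or a cylinder of circumference greater than $w$;
\item[-] {\it periodic} if $T$ is a cylinder of circumference at most $w$ whose core is essential in $N$, in which case $T$ covers the tube of a closed geodesic of length at most $w$;
\item[-] {\it vertical of degree $m$} if $T$ has circumference at most $w$ and is the $m$-fold cover of a tube of $M$, in which case $m\leq w$.
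\end{itemize}

\subsection{Decomposition of a leaf}

\begin{proposition}\label{decomp}
Fix $g$, $w$, $R'$ and a small $\e$. There are $\varphi_1,C>0$ such that every closed $k$-surface of genus $g$ contains at most $3g-3$ disjoint, essential, pairwise non-homotopic $\e$-necks of degree at most $w$, with the following properties.
\begin{itemize}
\item[(i)] The set ${\cal B}=\{\varphi>\varphi_1\}$ is covered by $C$ unit balls, and the boundaries of the necks lie within $2w$ of ${\cal B}$.
\item[(ii)] Every point outside ${\cal B}$ and outside the necks is wide or periodic.
\item[(iii)] If there are $3g-3$ necks, each complementary component lifts to a set of diameter at most $C$ in $M$.
\end{itemize}
\end{proposition}

\pf Choose a Margulis constant for the metrics $\I$, smaller than the systole of $N$. The thin part of $S$ consists of at most $3g-3$ disjoint annuli, which we call collars. Each lifts to $M$. Apply Lemma \ref{flat} with a precision $\e'$ much smaller than $\e$, so that the normal circles near vertical points lie well inside the collars.

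By (a), and because $\varphi$ vanishes either everywhere or nowhere on a leaf, $\varphi$ is bounded below on the $3w$-neighbourhood of $\{\varphi>\varphi_0\}$. There $\I\geq c\,\hI$. We can thus choose $\lambda>0$, less than half the Margulis constant, such that the $\I$-injectivity radius exceeds $\lambda$ within $2w$ of this set. By Lemma \ref{flat} again, choose $\varphi_1\leq\varphi_0$ such that the $\I$-injectivity radius is less than $\lambda$ at every vertical point with $\varphi\leq\varphi_1$.

In each collar containing a vertical point of $\I$-injectivity radius less than $\lambda$, pick one, $p_0$, of degree $m$. Move by unit steps along the axis of the flat charts, in both directions, as long as $\varphi\leq\varphi_0$. Each new point $p_i$ with $\varphi(p_i)\leq\varphi_0$ is vertical of degree $m$. Indeed its chart contains a normal circle of the previous chart, which is simple, essential in $S$ and null-homotopic in $N$.

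All these charts lie in one collar. Lifted to $M$, their axes form a pseudo-orbit of the geodesic flow with jumps $O(\e')$, which is $O(\e')$-shadowed by a geodesic. The lifted collar is bounded, so the process stops in both directions. The union of the unit cylinders is a graph over the $m$-fold tube of this geodesic. It is embedded, because points far apart along the geodesic are distinct in the lifted collar. This is our neck.

Its boundary lies within $2w$ of $\{\varphi>\varphi_0\}$. The $\lambda$-thin part of the collar is connected, by convexity of the displacement function. It meets the neck and misses its boundary, so it lies inside the neck. This proves (ii).

A ball of radius $1/2$ centred in ${\cal B}$ has $\I$-area bounded below, and the total $\I$-area is bounded. This proves (i). In case (iii) every collar carries a neck, so the complement is $\lambda$-thick. It is therefore covered by boundedly many $\I$-balls of radius $\lambda$.\fin

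\section{An upper bound in fixed genus}

The aim of this section is the following result.

\begin{proposition}\label{upper}
Let $g\geq2$. For suitable parameters in Proposition \ref{decomp}, we have $\bN(A,g)=O(A^{3g-4}e^{hA})$. Moreover, for every $T$, all but $O_T(A^{3g-5}e^{hA})$ of these leaves have $3g-3$ necks of degree one and length at least $T$.
\end{proposition}

Outside the necks, a leaf may still have large area. We show that this part carries arbitrarily little entropy, by coding it with large cells. Take $R\geq w$ large, $R'=100R$, and $\e$ small in terms of $w$ and $\e_0$. In this section $C$ depends only on $N$, $k$ and $g$, and other dependences are displayed.

\subsection{Cells}

Triangulate $S$ as in \ref{tri}. The triangles meeting a given neck form a {\it neck cell}. In the dual graph of the remaining triangles, choose a maximal $R$-separated set of {\it centres}, and a spanning forest joining every triangle to a nearest centre. The trees of this forest are the {\it ordinary cells}. Each of them lifts to the ball of radius $R$ about its centre in the universal cover $\tilde S$.

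Call an ordinary cell {\it singular} if its centre is within $10R$ of ${\cal B}$. There are at most $C(w,R)$ singular cells. Let $q$ be the number of the other ordinary cells. Their centres are wide or periodic; let $q'$ be the number of wide ones. The balls of radius $cR$ about these $q$ centres are disjoint and miss the necks. Each has area at least $cR$, and at least $cwR$ if its centre is wide. If $x$ is the area outside the necks, then
\begin{equation}\label{cells}
q\leq Cx/R,\qquad q'\leq Cx/(wR).
\end{equation}

\subsection{The code}

To each cell we attach a {\it model}, which is a piece of a leaf taken from a fixed list, and a {\it chart}. The chart is a $2$-Lipschitz embedding of the model under which the maps to $UN$ are $\e_0/2$-close. For an ordinary cell, the chart takes values in $\tilde S$ and covers the ball of radius $3R$ about the centre. For a neck cell, it takes values in $S$ and covers the cell. The following lists suffice.

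\begin{itemize}
\item[-] For a neck of length about $L$, $C(w)e^{hL}$ models. Move the endpoints of the geodesic to a fixed fine $\Gamma$-invariant discrete set, and use $\#\{\g\in\Gamma:d(o,\g o)\leq L\}\leq Ce^{hL}$.
\item[-] For a wide cell, $e^{CR}$ models. Take discs in the universal covers of tubes, centred at an $e^{-CR}$-dense set of frames.
\item[-] For a periodic cell, $C(w)$ models. There are finitely many closed geodesics of length at most $w$, and we centre the discs at a fixed fine subset of their tubes.
\item[-] For a singular cell, $C(R)$ models, by (a).
\end{itemize}
Fix an $r_0/20$-dense set of {\it marks} in each model. A wide or periodic model needs at most $CR^2$ marks.

Next we form a graph whose vertices are the cells. It has an edge for each side of a triangle on the boundary of a neck cell; there are at most $C(w)$ of these. Every other side not crossed by the forest, and not interior to a neck cell, defines an arc joining two centres. We keep one such side for each homotopy class of arcs in $S$, and discard the null-homotopic loops. By Euler's formula the graph has at most $3q+C(w,R)$ edges, and it embeds in $S$. For each edge, choose a point $z$ on the corresponding side, and label the edge with the marks nearest to $z$ in the two charts.

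The {\it code} of $S$ is this abstract graph, with its models and labels.

\begin{lemma}
The code determines the primitive leaf.
\end{lemma}

\pf Let $S$ and $S'$ have the same code. Composing charts gives, for each cell, a map to $S'$, which we straighten. At the point $z$ of a labelled edge, the two maps have values within $2r_0/5$ of each other. Their straightenings thus agree at $z$, and so along the side.

If two lifted ordinary cells are adjacent in $\tilde S$, each is connected and lies in the chart of the other. Agreement at one common point therefore gives agreement along all their common sides. By the choice of the edges, every adjacent pair has a translate containing a labelled point. Hence the straightenings glue, and \ref{straight} applies.\fin

\subsection{Proof of Proposition \ref{upper}}

Any embedded graph can be completed to a map with a comparable number of edges. By Lemma \ref{maps}, there are at most $C(w,R)\,C^q$ possible graphs. The edges at singular or neck cells are bounded in number, and their labels take boundedly many values.

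Fix the degrees $m_i$ of the necks, and their lengths $L_i$ up to $1$. For given $q$ and $q'$, the number of codes is at most
$$C(w,R)\,\big(C(w)R^C\big)^q\,e^{CRq'}\,e^{h\sum L_i}.$$
Lemma \ref{neck} gives $x\leq y+C(w)$, where $y=A-\sum m_iL_i$. Use (\ref{cells}), choosing first $w$ and then $R$ large. After summing over $q$ and $q'$, the number of leaves is at most a constant times
$$\exp\Big(h\sum L_i+\frac{hy}4\Big)=\exp\Big(hA-\frac{3hy}4-h\sum(m_i-1)L_i\Big).$$

Now sum over the integer parts of the $L_i$, subject to $y\geq-C(w)$. The sums over necks of degree at least $2$ converge. Suppose that $j$ necks have degree one and length at least $T$. If $j\geq1$, the sum over one of them is geometric, and each of the others contributes a factor $O(A)$. The total is $O_T(A^{\max(j-1,0)}e^{hA})$, and $j\leq3g-3$.\fin

\section{Trivalent leaves}

In this section we count the leaves singled out by Proposition \ref{upper}.

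\subsection{Surfaces with three cusps}\label{pants}

Let $\mu_o$ be the Patterson--Sullivan measure. The Bowen--Margulis measure $m$ on $UN$ is $e^{2h(\xi|\eta)_o}d\mu_o(\xi)d\mu_o(\eta)dt$. For a triple $\xi$ of distinct points of $\di$, let $\Pi(\xi)$ be the solution for the complement of $\xi$.

Seen from a point far out on the ray $[o,\xi_j)$, the triple is close to a pair of points. By Corollary \ref{haus}, the part of $\Pi(\xi)$ beyond distance $t$ from $o$ consists of three infinite $\e$-necks of degree one about these rays. Here $\e\to0$ as $t\to\infty$, locally uniformly in $\xi$. By Lemma \ref{neck}, the limit
$$W(\xi)=\lim_{t\to\infty}\big(\cA(\Pi(\xi)\cap B(o,t))-3t\big)$$
exists, and by Corollary \ref{haus} it is continuous in $\xi$.

Moving $o$ changes $W$ by the sum of three Busemann cocycles, and this cancels the change in $\mu_o^3$. Thus $e^{-hW}\mu_o^3$ is $\Gamma$-invariant. The group $\Gamma$ acts properly and cocompactly on triples, and we let $Z$ be the mass of the quotient. Equivalently,
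$$Z=\int\rho\,e^{-hW}d\mu_o^3,$$
where $\rho\geq0$ is a continuous, symmetric, compactly supported function on triples with $\sum_\g\rho(\g\xi)=1$. We fix such a $\rho$.

\subsection{Markings}

Let $G$ be a connected trivalent graph with $V=2g-2$ vertices and $E=3g-3$ edges. A {\it marking} $\g$ assigns an element $\g_e\in\Gamma$ to each oriented edge, the opposite orientation receiving the inverse. The group $\Gamma^V$ acts on markings, and its orbits are the homotopy classes of maps $G\to N$.

Put $\ell_e=d(o,\g_eo)$. Let $\eta_v$ be the triple of endpoints of the rays from $o$ through the points $\g_eo$, for the three edges leaving $v$. The {\it weight} of the marking is $\prod_v\rho(\eta_v)$. A marking is {\it $T$-admissible} if its weight is positive and every $\ell_e\geq T$.

\begin{proposition}\label{build}
For large $T$, a $T$-admissible marking defines a closed $k$-surface $S(\g)$ of genus $g$, which depends only on its orbit. Uniformly as $T\to\infty$,
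$$\cA(S(\g))=\sum_e\ell_e+\sum_vW(\eta_v)+o(1),$$
and $m_{S(\g)}$ is asymptotic to the normalised area measure on the tubes of the edges.
\end{proposition}

\pf The marking maps the universal cover of $G$ to a geodesic tree in $M$, with long edges and angles bounded below. This tree is quasi-isometrically embedded. By the ping-pong lemma, $\pi_1(G)$ maps isomorphically to a Schottky group $F$, with limit set $\Lambda$ and domain of discontinuity $\Omega$. The horizons of the normal circles at the midpoints of the edges cut $\Omega$ into pairs of pants, one for each vertex. Let $S(\g)$ solve the closed problem $\Omega/F$.

Seen from a point of an edge at distance at least $t$ from its ends, $\Lambda$ is close to the endpoints of the geodesic containing that edge. By Corollary \ref{haus}, this part of the edge carries an $\e$-neck of degree one, with $\e\to0$ as $t\to\infty$. Its area is $\ell_e-2t+O(\e)$.

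Seen from a vertex $v$, the set $\Lambda$ is close to $\eta_v$. As $T\to\infty$ with $t$ fixed, the piece bounded by the three adjacent necks is therefore asymptotic to the corresponding piece of $\Pi(\eta_v)$. The area of the latter is $W(\eta_v)+3t+o(1)$ as $t\to\infty$. Adding up, and using $2E=3V$, gives the formula. The pieces at the vertices have area $O(t)$, which gives the last assertion.\fin

\begin{proposition}\label{conv}
For every $T$ there is $T'$ such that every leaf with $3g-3$ necks of degree one and length at least $T'$ is of the form $S(\g)$, with $\g$ a $T$-admissible marking of the graph dual to the necks.
\end{proposition}

\pf The complementary components are pairs of pants, and they lift to $M$. By Lemma \ref{local}, we may choose their boundary circles so that $D$ maps each one homeomorphically onto the horizon of the normal circle at the start of its neck. Cap each circle with the horizon of the half-sphere of directions pointing into the neck. This extends $D$ to a local homeomorphism from a sphere to $\di$, which must be a homeomorphism. So each pair of pants develops onto the complement of three disjoint discs.

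By Proposition \ref{decomp}(iii), each pair of pants stays at bounded distance from a point of $\Gamma o$. Choosing these points defines a marking with $\ell_e\geq T'-C$. Seen from such a point, each of the three discs contains a visual ball of definite radius about the direction of its neck. The triples $\eta_v$ thus lie in a fixed compact set. For $T'$ large, a bounded element of $\Gamma^V$ makes the marking $T$-admissible.

Finally, consider the cover of the leaf associated with the universal cover of $G$. It is a tree of pairs of pants, which $D$ embeds because the discs are nested. The discs shrink to the ends of the tree, so the image is $\Omega$. We conclude by (b).\fin

\subsection{Proof of Theorem A}\label{count}

Let $T$ be large. The markings with $\sum\ell_e\leq A+C$ and some $\ell_e\leq T+C$ number $O_T(A^{E-2}e^{hA})$. This is negligible, so we may disregard what happens near the threshold $T$.

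{\it Weights.} Two $T$-admissible markings in one orbit differ by a bounded element of $\Gamma^V$, since each vertex lies near the centre of the ends of its three branches. A bounded element $(\theta_v)$ changes $\eta_v$ into $\theta_v\eta_v$, up to an error tending to $0$ as $T\to\infty$. The action on these markings is free, as $F$ has trivial centraliser. Hence the weights in an orbit add up to $1+o(1)$.

{\it Multiplicities.} The cores of the necks of $S(\g)$ are homotopic to $3g-3$ closed $\I$-geodesics shorter than the Margulis constant, and there can be no others. Thus $S(\g)$ determines its dual graph, and the homotopy class of the map from this graph to $N$ through which the immersion factors. The orbits producing $S$ therefore come from the $|\Aut\,G|$ isomorphisms of $G$ with the dual graph. Two of these orbits coincide only if $S$ has a nontrivial automorphism, and then $S$ is not primitive.

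A non-primitive $S(\g)$ covers, with degree less than $g$, a leaf of area at most $A/2$ and genus at most $g$. By Proposition \ref{upper} these are negligible.

{\it The sum.} Roblin's theorem \cite[Th\'eor\`eme 4.1.1]{Ro} states that
$$h\|m\|e^{-ht}\sum_{d(o,\g o)\leq t}\delta_{\g o}\otimes\delta_{\g^{-1}o}\longrightarrow\mu_o\otimes\mu_o .$$
So the two directions and the length of a long edge are asymptotically distributed as $\|m\|^{-1}\mu_o\otimes\mu_o\otimes e^{h\ell}d\ell$. The $2E$ directions are grouped into the $V$ triples $\eta_v$. By Proposition \ref{build}, the total weight of the $T$-admissible markings with $\cA(S(\g))\leq A$ is, up to a factor tending to $1$ as $A$ and then $T$ tend to infinity,
$$\frac1{\|m\|^E}\int\prod_v\rho(\eta_v)\,d\mu_o^3(\eta_v)\int_{\sum\ell_e\leq A-\sum W(\eta_v)}e^{h\sum\ell_e}\,d\ell\ \sim\ \frac{Z^V}{\|m\|^E}\,\frac{A^{E-1}e^{hA}}{h\,(E-1)!}.$$
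Divide by $|\Aut\,G|$ and sum over $G$. By Propositions \ref{upper} and \ref{conv}, the leaves not yet counted are negligible.\fin

\subsection{Proof of Theorem B}

Let $f$ be continuous on $\cN$, and let $\bar f(u)$ be its average over the circle normal to $u\in UN$ in the tube of $u$. Fix $\delta>0$. Call $\g\in\Gamma$ {\it atypical} if the mean of $\bar f$ along $[o,\g o]$ differs by more than $\delta$ from $\int\bar f\,dm/\|m\|$.

These segments are separated orbit segments, and the measure of maximal entropy is unique. The usual large deviation bound (see \cite{Ki}) shows that there are $O(e^{(h-c)t})$ atypical elements of length at most $t$. So only $O(A^{E-2}e^{hA})$ markings with $\sum\ell_e\leq A+C$ have an atypical edge. For the other $T$-admissible markings, Proposition \ref{build} gives $|m_{S(\g)}(f)-m_{\cal T}(f)|\leq2\delta$ when $T$ is large.\fin

\section{Covers with a handle}

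A closed $k$-surface has very many covers, but they all define the same leaf. We make them into distinct leaves by adding a handle, a Klein--Maskit combination akin to the fusion of \cite[\S9.3]{L2}.

\begin{proposition}\label{handle}
Let $S_0$ be a primitive closed $k$-surface, and $\chi=|\chi(S_0)|$. For large $n$, there are at least $(n!)^\chi/Cn$ distinct closed $k$-surfaces of area at most $n\cA(S_0)+o(n)$, each covering a primitive leaf with degree at most $C$. If $N$ is hyperbolic and $S_0\subset\cP$, the error $o(n)$ is $O(\log n)$.
\end{proposition}

\subsection{Proof of Proposition \ref{handle}}

The metrics $\tau$ and the function $\varphi$ refer here to the hyperbolic structure.

{\it Construction.} Choose disjoint closed round discs $\Delta_1,\Delta_2$ in a projective chart of $S_0$. Pairs of fixed points of elements of $\Gamma$ are dense, so some element has its attracting point inside $\Delta_1$ and its repelling point inside $\Delta_2$. Let $\g$ be a large power of it. Then $\g$ maps $\Delta_2\setminus\Delta_2'$ onto $\Delta_1\setminus\Delta_1'$, up to boundaries, for small discs $\Delta'_j\subset\Delta_j$.

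A subgroup of index $n$ of $\pi_1(S_0)$ gives a cover $Y$ with a lift of the chart. Remove the discs $\Delta'_j$ from $Y$, and identify the two open annuli by $\g$. We call the resulting annulus the {\it handle}. We obtain a closed problem with $|\chi|=n\chi+2$. Let $S$ be its solution and $\tau'$ its metric.

{\it Comparison.} Let $\tau^-$ be equal to $\tau_Y$ off the handle, and to $\max(\tau_Y,\g_*\tau_Y)$ on it. For a large power $\g$, the first term is the larger one near $\partial\Delta_1$, and the second near $\partial\Delta_1'$. So $\tau^-$ is continuous, and it is locally a maximum of metrics of $k$-surfaces. Lemma \ref{max}, applied at a maximum of $\tau^-/\tau'$ and to the discs of a fixed atlas, gives
$$\tau^-\leq\tau'\leq C\tau^- ,$$
with $C$ independent of $Y$ and $n$.

By Proposition \ref{crit}, $S$ is arbitrarily close to $S_0$ at all points far enough from the handle, for both ambient metrics. A bounded neighbourhood of the handle has bounded area. Summing over the lifts of the triangles of $S_0$, we find $\cA(S)=n\cA(S_0)+o(n)$.

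Suppose $S_0\subset\cP$. At a point at Poincar\'e distance $r\geq1$ from the handle, apply Lemma \ref{max} to the ball of radius $r$ in the universal cover of $Y$. This gives $\tau'\leq\coth^2(r/2)\,\tau_Y$. The points within distance $r$ of the handle have area at most $C\min(e^r,n)$. Hence ${\rm Area}(\tau')\leq{\rm Area}(\tau_Y)+C\log n$, and we conclude by (\ref{areatau}).

{\it The degree.} Let $\varphi_*$ be half the minimum of $\varphi$ on $S_0$. If $\varphi\geq\varphi_*$ on $S$, then $\I$ is uniformly bi-Lipschitz to $\tau'$ and its injectivity radius is bounded below. The moduli of essential annuli in $S$ are then bounded in terms of $\varphi_*$. We take the power $\g$ so large that the handle violates this bound.

The set $\{\varphi<\varphi_*\}$ is thus nonempty. It lies within a bounded distance of the handle, and it is a union of fibres of the covering onto the primitive leaf. The points of a fibre are uniformly separated, by (a). So the degree is bounded.

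{\it The number.} There are $(2+o(1))\,n\,(n!)^\chi$ subgroups of index $n$ \cite{MP}. The subgroup is recovered from $S$ and the position of the handle, by cutting and restoring the discs. This position is a morphism from a fixed annulus to the $\Gamma$-cover of $S$, and it is determined by the image of one point. That image has a prescribed horizon. Its normal vector lies in a fixed compact set, by the bounds on $\tau'$ and the gradient estimate in the proof of Proposition \ref{crit}. By Lemma \ref{local}, there are at most $C\cA(S)\leq Cn$ such points.\fin

\subsection{Proof of Theorem C}\label{proofC}

The upper bound is (\ref{crude}). For the lower bound, choose $S_0$ with $\cA(S_0)/\chi<a+\delta<2a$. Take $n$ as large as possible so that the surfaces of Proposition \ref{handle} have area at most $A$. The logarithm of their number is at least $(a+\delta)^{-1}A\log A$ for large $A$.

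Those which are not primitive cover, with bounded degree, a leaf of area at most $A/2$. There are at most $C^A\bN(A/2)$ of them, which is negligible by (\ref{crude}). This proves the first assertion.

By (\ref{crude}), the leaves with $2g\leq(1-\delta)A/a$ are then negligible. The second assertion follows, since $a(2g-2)\leq\cA(S)\leq A$.\fin

\section{Constant curvature}

In this section $N$ is hyperbolic. The Gauss--Bonnet formula gives
\begin{equation}\label{ratio}
\frac{|\chi(S)|}{\cA(S)}=\frac{1-k}{\sqrt k}\int\varphi\,dm_S\leq\frac{1-k}{2\sqrt k}.
\end{equation}
By \cite{KM1}, $\Gamma$ contains closed surface groups whose limit sets are $(1+\e)$-quasicircles, for arbitrarily small $\e$. By compactness of normalised quasicircles, each point of a complementary domain lies in a round disc whose Poincar\'e metric at that point is $1+o(1)$ times that of the domain. Lemma \ref{max} and (\ref{areatau}) then show that (\ref{ratio}) is asymptotically sharp, as is also observed in \cite{ALS2}. Thus $a=2\sqrt k/(1-k)$.

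\subsection{Proof of Theorem D}

Let ${\cal K}$ be the closure of the set of the measures $m_S$; it is compact. Every $\mu\in{\cal K}$ lifts to a measure on the unit tangent bundle of the lamination, invariant under rotations and under the leafwise geodesic flow. In particular its support is a union of leaves.

If $\int\varphi\,d\mu=1/2$, these leaves are totally umbilic, so they belong to $\cP$. The lift of $\mu$ is then a ${\rm PSL}_2({\mathbb R})$-invariant measure on $\Gamma\backslash{\rm PSL}_2({\mathbb C})$. By Ratner's theorem \cite{Ra},
$$\mu=\alpha\,m_\cP+\sum_i\alpha_i\,m_{P_i},$$
where the $P_i$ are distinct compact leaves of $\cP$. Put $\chi_i=|\chi(P_i)|$. Define
$$\Theta(\mu)=1+\sum_i\alpha_i\log(\chi_i/\alpha_i)$$
if $\int\varphi\,d\mu=1/2$ and $\alpha=0$, and $\Theta(\mu)=+\infty$ in all other cases.

\begin{proposition}\label{theta}
Let $\mu\in{\cal K}$ and $\theta<\Theta(\mu)$. There is a neighbourhood ${\cal U}$ of $\mu$ such that, for large $A$, at most $\exp(X\log X-\theta X)$ leaves satisfy $\cA(S)\leq A$ and $m_S\in{\cal U}$.
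\end{proposition}

If $\int\varphi\,d\mu<1/2$, then (\ref{crude}) and (\ref{ratio}) give the stronger bound $\exp((1-c)X\log X)$. The two other cases are treated in \ref{liouville} and \ref{approx}. Let us first deduce Theorem D.

In case (i), the only measure of ${\cal K}$ with $\int\varphi\,d\mu=1/2$ is $m_\cP$. Cover the complement of a neighbourhood of $m_\cP$ by finitely many sets ${\cal U}$. The corresponding leaves are negligible by Theorem C. Since $\Theta=+\infty$ on ${\cal K}$, the estimate on $\bN(A)$ follows by compactness as well.

In case (ii), we have $\Theta(\mu)\geq1+\log\chi_0$, with equality only for $\mu=m_P$ and $|\chi(P)|=\chi_0$. Apply Proposition \ref{handle} to such a $P$, with $n=X/\chi_0-O(\log A)$, and discard the non-primitive surfaces as in \ref{proofC}. Stirling's formula gives
$$\log\bN(A)\geq X\log X-(1+\log\chi_0)X-O(\log^2A).$$
Both assertions now follow from Proposition \ref{theta} and the compactness of ${\cal K}$.\fin

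In the remaining two cases we may assume that $\cA(S)\geq(1-\delta')A$, for any fixed $\delta'>0$, because the other leaves are negligible by (\ref{crude}). We shall also use the following remark. The number of vertices of the triangulation of $S$ lying in a closed set is at most $CA$ times the $m_S$-mass of the leafwise $\delta_0$-neighbourhood of that set. When $m_S$ is close to $\mu$, this mass is bounded by the $\mu$-mass plus an arbitrarily small error.

\subsection{Measures with a Liouville component}\label{liouville}

Suppose $\alpha>0$, and let $p>0$. Choose a finite union $\cX$ of leaves $P_i$ such that the others have total mass at most $p$.

Every vector of $U\HH$ is normal to the equidistant $k$-surface of a unique oriented plane. Lift each set of the coarse partition to $U\HH$. Subdivide it into {\it slabs}, using a grid of mesh $\e$ in the $3$-dimensional manifold of oriented planes. The {\it fine label} of a vertex is its slab. This label is {\it rare} if the closed slab misses $\cX$. An edge is {\it straight} if the plane varies by at most $\e$ along it. Let $S_1$ be the union of the triangles whose three vertices are rare.

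For $\e$ small and $m_S$ close enough to $\mu$, the following hold, with $C$ independent of $p$ and $\e$.
\begin{itemize}
\item[(1)] At most $A/|\log\e|$ edges are not straight, since $\mu$ is carried by $\cP$. Along a straight edge, the fine label of one end leaves at most $C$ possibilities for the other.
\item[(2)] Each rare label occurs at most $C(p+\e^3)A$ times.
\item[(3)] The area of $S_1$ is at least $\alpha A/2$, and the number of its boundary edges is an arbitrarily small multiple of $A$.
\end{itemize}
For (3), note that the slabs which are not rare lie in a neighbourhood of $\cX$ shrinking to $\cX$ as $\e\to0$. Apart from edges which are not straight, $\partial S_1$ lies in a closed part of such a neighbourhood which misses $\cX$. The $\mu$-mass of that part tends to $0$.

The curvature of $\hI$ is continuous on $\cN$ and equals $(k-1)/2$ on $\cP$. By (3) and the Gauss--Bonnet formula, $-\chi(S_1)\geq c\alpha A$. Now choose a cut graph as in \ref{tri}. The spanning tree has no more edges in $S_1$ than $S_1$ has vertices. The dual tree crosses no more interior edges of $S_1$ than $S_1$ has triangles. So $S_1$ contains at least $-\chi(S_1)-|\partial S_1|\geq c'\alpha A$ free edges.

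Code $S$ as in Lemma \ref{maps}. Record in addition the fine label of each vertex and, on each half of a free edge, the fine label of the opposite end. There are at most $C\e^{-3}$ slabs, so by (1) all the data except the pairing take at most $C^A$ values. A half-edge has at most $CA$ possible partners. By (2), it has at most $C(p+\e^3)A$ if it lies in $S_1$. Since $2g\leq X+2$, the number of leaves is at most
$$C^AA^{X+2}(p+\e^3)^{c'\alpha A}.$$
As $p$ and $\e$ are arbitrarily small, this proves Proposition \ref{theta} when $\alpha>0$.\fin

\subsection{Approximate covers}\label{approx}

Suppose $\alpha=0$. Fix $r$, and put $\cX=P_1\cup\dots\cup P_r$ and $\delta=\sum_{i>r}\alpha_i$. Constants $C$ are independent of $r$. We write $o(A)$ for a quantity which, for fixed $r$, is an arbitrarily small multiple of $A$ once the auxiliary parameters and ${\cal U}$ are suitably chosen.

{\it Lifted triangles.} Choose on each $P_i$ a net in general position. On the part of $S$ which is $\e$-close to $\cX$ in $\cN$, the nearest point projection to $\cX$ is almost a local isometry. Pull back the nets, and extend them to a net of $S$. Away from the frontier of this part, the Delaunay triangles are lifts of those of the $P_i$. We call them {\it lifted}.

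As in (3) above, only $o(A)$ triangles lie at the frontier between lifted and non-lifted triangles. At most $C\delta A+o(A)$ triangles are not lifted. Each simplex of $P_i$ has $n_i+o(A)$ lifts, where $n_i=\alpha_iX/\chi_i$.

{\it A periodic cut graph.} In the dual graph of $P_i$, take a spanning tree and one further edge, closing a non-separating cycle $c_i$. Let $G_i$ be the graph formed by all vertices of $P_i$ and the edges which this subgraph does not cross. The number of edges of $G_i$ exceeds the number of its vertices by $\chi_i$.

Lift the dual subgraphs to the lifted triangles of $S$. Each component of the lift contains at most one cycle, which covers some $c_i$. The components without a cycle touch the frontier, so there are $o(A)$ of them. At most $CA/L$ of the cycles are longer than $L$.

The leaves having $s\geq\beta A$ cycles of length at most $L$ are negligible, for any fixed $\beta$ and $L$, provided the frontier is much smaller than $\beta A$. To see this, cut $S$ along these cycles. If there are at most $s/2$ components, the cycles span a subspace of dimension at least $s/2$ in homology. Otherwise, at least $s/4$ components have size at most $C/\beta$ and miss the frontier. Each of them contains a finite cover of some $P_i\setminus c_i$, and so has positive genus. In both cases, cycles of bounded length span a subspace of dimension at least $s/4$. By Lemma \ref{maps}, applied to the dual graph, there are at most $\exp((1-c)X\log X)$ such leaves, for some $c>0$ and large $A$.

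We may therefore assume that the lift has $o(A)$ components. Remove one edge from each cycle, and complete the result to a spanning tree of the dual graph of $S$. Let $G$ be the corresponding cut graph.

Call a vertex {\it standard} if its star is lifted and $G$ coincides there with the lift of $G_i$. Call an edge of $G$ standard if both its ends are. The numbers $n_v$ and $n_e$ of standard lifts of a vertex $v$ or an edge $e$ of $G_i$ are $n_i+o(A)$. The numbers $V'$ and $E'$ of the other vertices and edges of $G$ are at most $C\delta A+o(A)$.

{\it The count.} A triangulation of a polygon is determined by the number of triangles at each corner, as one sees by removing ears. So $S$ is determined by the graph $G$, together with the following data at each vertex: its label, its cyclically ordered half-edges in the triangulation, and which of these belong to $G$. At a standard vertex, these data are given by its projection to $G_i$. At any other vertex they take at most $C$ values.

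Let $V$ be the number of vertices, and number them. Each leaf gives at least $V!/CA$ numbered structures. For given $n_v$, $n_e$, $V'$ and $E'$, such a structure is obtained by the following choices:
\begin{itemize}
\item[-] the data at the vertices, in at most $C^{V'}V!/(V'!\prod n_v!)$ ways;
\item[-] the $2E'$ halves of the non-standard edges, among at most $CA$ half-edges, and their pairing, in at most $2^{E'}E'!$ ways once they are chosen;
\item[-] the pairing of the other half-edges, in at most $\prod n_e!$ ways.
\end{itemize}
There are polynomially many values of $(n_v,n_e,V',E')$. Up to a factor $\exp(C\delta|\log\delta|A+o(A))$, the number of leaves is thus at most the largest value of
$$\frac{E'!\,\prod n_e!}{V'!\,\prod n_v!}.$$

Use $\log x!=x(\log A-1)+x\log(x/A)+O(\log A)$. Because $G$ has one face, we have exactly
$$E'+\sum n_e-V'-\sum n_v=2g-1\leq X+1.$$
Up to the same error, the logarithm of the number of leaves is therefore at most
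$$X(\log A-1)+\sum_{i\leq r}\chi_in_i\log\frac{n_i}A
=X\log X-X\Big(1+\sum_{i\leq r}\alpha_i\log\frac{\chi_i}{\alpha_i}\Big)+O(\delta A).$$
Letting $r$ grow, so that $\delta\to0$, proves Proposition \ref{theta}.\fin

\begin{thebibliography}{ALS2}

\bibitem[ALS1]{ALS1} S. Alvarez, B. Lowe, G. Smith, {\it Foliated Plateau problems and asymptotic counting of surface subgroups}, arXiv:2212.13604.

\bibitem[ALS2]{ALS2} S. Alvarez, B. Lowe, G. Smith, {\it Rigidity of the hyperbolic marked energy spectrum and entropy for $k$-surfaces}, J. \'Ec. polytech. Math. 12 (2025), 1197--1227.

\bibitem[B]{LB} L. Bowen, {\it A generalization of the prime geodesic theorem to counting conjugacy classes of free subgroups}, arXiv:math/0606162.

\bibitem[CMN]{CMN} D. Calegari, F. C. Marques, A. Neves, {\it Counting minimal surfaces in negatively curved 3-manifolds}, Duke Math. J. 171 (2022).

\bibitem[E]{Ep} C. Epstein, {\it Envelopes of horospheres and Weingarten surfaces in hyperbolic 3-space}, preprint, Princeton, 1984.

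\bibitem[ES]{ES} V. Erlandsson, J. Souto, {\it Counting geodesics of given commutator length}, arXiv:2304.10274.

\bibitem[KM1]{KM1} J. Kahn, V. Markovi\'c, {\it Immersing almost geodesic surfaces in a closed hyperbolic three manifold}, Ann. of Math. 175 (2012).

\bibitem[KM2]{KM2} J. Kahn, V. Markovi\'c, {\it Counting essential surfaces in a closed hyperbolic three-manifold}, Geom. Topol. 16 (2012).

\bibitem[KMS]{KMS} J. Kahn, V. Markovi\'c, I. Smilga, {\it Geometrically and topologically random surfaces in a closed hyperbolic three manifold}, arXiv:2309.02847.

\bibitem[K]{Ki} Y. Kifer, {\it Large deviations, averaging and periodic orbits of dynamical systems}, Comm. Math. Phys. 162 (1994).

\bibitem[L1]{L1} F. Labourie, {\it Probl\`emes de Monge-Amp\`ere, courbes holomorphes et laminations}, Geom. Funct. Anal. 7 (1997).

\bibitem[L2]{L2} F. Labourie, {\it Un lemme de Morse pour les surfaces convexes}, Invent. Math. 141 (2000).

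\bibitem[L3]{L3} F. Labourie, {\it Random $k$-surfaces}, Ann. of Math. 161 (2005), 105--140.

\bibitem[MP]{MP} T. M\"uller, J.-C. Puchta, {\it Character theory of symmetric groups and subgroup growth of surface groups}, J. London Math. Soc. 66 (2002).

\bibitem[Ra]{Ra} M. Ratner, {\it On Raghunathan's measure conjecture}, Ann. of Math. 134 (1991).

\bibitem[Ro]{Ro} T. Roblin, {\it Ergodicit\'e et \'equidistribution en courbure n\'egative}, M\'em. Soc. Math. Fr. 95 (2003).

\bibitem[S]{Sm} G. Smith, {\it On the asymptotic Plateau problem in Cartan--Hadamard manifolds}, arXiv:2107.14670.

\end{thebibliography}

\end{document}
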